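\documentclass[11pt,oneside,a4paper]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\Hf}{\mathrm{H}^1_{\mathtt f}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\cor}{\mathrm{cor}}
\DeclareMathOperator{\codim}{codim}

\begin{document}

\title{Heegner cycles and Selmer groups of rank one for a positive proportion of newforms of prime level}
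\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Fix an even weight $k\geq 4$. We prove that for a positive proportion of the newforms of weight $k$ and large prime level $p$, the $p$-adic Bloch--Kato Selmer group has dimension one and is spanned by the class of a Heegner cycle. The proof reduces these classes modulo $p$ to Heegner divisors on $X_0(p)$. We then show that many of these divisors remain independent modulo $p$, by means of a new estimate for points of small height on abelian varieties of large dimension.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $f$ be a newform of even weight $k$ and trivial character. The conjectures of Beilinson, Bloch and Kato \cite{BK} predict that the Selmer group of $f$ is spanned by classes of algebraic cycles, and that its dimension is the order of vanishing of $L(f,s)$ at $s=k/2$. When the sign of the functional equation is $-1$, this dimension is expected to be $1$ for almost all $f$.

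In weight $2$ this expectation is confirmed for most forms of prime level. By Gross--Zagier \cite{GZ} and Kolyvagin \cite{Ko}, the condition $L'(f,1)\neq 0$ implies that a Heegner point spans the Selmer group. Kowalski, Michel and VanderKam \cite{KMV} proved that this condition holds for at least $7/8$ of the forms of sign $-1$, as the level tends to infinity.

In higher weight, Heegner points are replaced by Heegner cycles on Kuga--Sato varieties. Zhang \cite{Zh} related their heights to $L'(f,k/2)$, and Nekov\'a\v r \cite{Ne1} bounded the Selmer group when the $p$-adic Abel--Jacobi image of a Heegner cycle is non-zero. These two theorems cannot be combined, because the Abel--Jacobi map is not known to be injective (see \cite{Vi} for a recent discussion). Analytic non-vanishing results therefore give no upper bound for the Selmer groups of forms of sign $-1$. Non-zero Heegner classes have been obtained instead by $p$-adic variation, in Hida families \cite{Ho} and in anticyclotomic towers \cite{CH}, or from converse theorems which assume that the Selmer rank is one \cite{Wa,LPV}. To our knowledge, none of these methods reaches a positive proportion of the forms of a given weight $k\geq 4$ and large prime level.

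\vspace{0.2cm}

The purpose of this paper is to obtain such a proportion. Write $k=2r+2$ and fix, for each prime $p$, an embedding $\bar\QQ\hookrightarrow\bar\QQ_p$. For a newform $f\in S_k(\Gamma_0(p))$, let $V_f$ be the two-dimensional $\bar\QQ_p$-representation of $G_\QQ$ with cyclotomic determinant on which the arithmetic Frobenius at $\ell\neq p$ has trace $a_\ell(f)/\ell^r$. Let $\Hf(\QQ,V_f)$ be its Bloch--Kato Selmer group. Note that the coefficient prime is the level.

\begin{theorem}\label{thm:main}
Let $k\geq 4$ be even and $\epsilon>0$. For every sufficiently large prime $p$, there are at least $(7/384-\epsilon)p$ newforms $f\in S_k(\Gamma_0(p))$ of sign $-1$ such that
\[
\dim \Hf(\QQ,V_f)=1
\]
and $\Hf(\QQ,V_f)$ is spanned by the $p$-adic Abel--Jacobi image of a Heegner cycle, traced to $\QQ$.
\end{theorem}

There are asymptotically $(k-1)p/24$ newforms of sign $-1$, so the proportion obtained among them is $7/(16(k-1))$. For these forms the Abel--Jacobi map is surjective onto the Selmer group, as conjectured.

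The proof begins with a congruence. With a suitable lattice in the coefficient system on $Y_0(p)$, the Heegner classes of weight $k$ reduce modulo $p$ to the Kummer classes of Heegner divisors in $J=J_0(p)$. Reductions to weight two of this kind go back to Shimura, Hida and Ash--Stevens \cite{AS}, and were applied to CM points in \cite{Ho,ChH,JLZ}. We are then left to show that the Heegner divisors span a large subspace of $J(\QQ)/pJ(\QQ)$. They span a large subspace of $J(\QQ)\otimes\QQ$, and their heights are small. If too many of their combinations were divisible by $p$, then $J(\QQ)$ would contain a very dense lattice. This is excluded by the following theorem, which is the main new ingredient.

Call a subgroup $\Lambda$ of an abelian variety $A$ \emph{thin} if $\mathrm{rank}(\Lambda\cap B)\leq\dim B$ for every abelian subvariety $B$ of $A_\CC$. We write $h_F(A)$ for the stable Faltings height, and $\hat h$ for the N\'eron--Tate height attached to twice a principal polarization.

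\begin{theorem}\label{thm:index}
For every $\epsilon\in(0,1/4)$ the following holds when $g$ is sufficiently large. Let $A/\QQ$ be a principally polarized abelian variety of dimension $g$, with good reduction at $2$ and $h_F(A)\leq g(\log g)^2$. Let $y_1,\dots,y_M\in A(\QQ)$ be independent points generating a thin subgroup, and let $\beta>0$ satisfy $\sum_i\hat h(y_i)\leq g\beta^2$. Then for every integer $m\geq\beta g^{1/4+\epsilon}$, the subgroup of $A(\QQ)/mA(\QQ)$ generated by the $y_i$ has order at least
\[
20^{-g}\left(\frac{m}{\beta g^{1/4+\epsilon}}\right)^{M-\epsilon g}.
\]
\end{theorem}

Points of small height have been counted by Masser \cite{Mas} and, with explicit dependence on the dimension, by Gaudron and R\'emond \cite{GR2}. Their estimates concern heights below a small threshold. In our application $m=p$, $g\sim p/12$ and $\beta$ is about $p^{1/4}$, so the exponent of $g$ is decisive: with $3/4$ in place of $1/4$ the theorem would give nothing.

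The proof of Theorem \ref{thm:index} uses $2$-adic interpolation determinants, as in Laurent \cite{Lau} and Heath-Brown \cite{HB}, within Bost's theory of slopes \cite{Bo1}, together with a Schwarz lemma in the spirit of Serre \cite{Se}. The zero estimate proceeds by intersecting translates, as in Philippon \cite{Ph}, but two changes are needed to avoid losing powers of $g$. We count components with a vanishing theorem instead of B\'ezout's theorem, an idea whose origins are in \cite{Bom,EV}, and we choose the translations one at a time so that their sums stay short.

Theorem \ref{thm:main} does not assert that $L'(f,k/2)\neq0$ for the same forms. Under the generalized Riemann hypothesis, this derivative is non-zero for at least $15/16$ of the forms of sign $-1$ \cite{ILS}. On that hypothesis it follows that $\mathrm{ord}_{s=k/2}L(f,s)=\dim\Hf(\QQ,V_f)=1$ for a positive proportion of the forms of weights $4$ and $6$.

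\section{Small points on abelian varieties of large dimension}\label{sec:small}

This section proves Theorem \ref{thm:index}. We first show that a large ball in a dense lattice of rational points imposes very few conditions on the sections of a line bundle. We then show that this is geometrically impossible if the lattice is thin and of large rank.

\subsection{General setting}

Let $A$ be as in Theorem \ref{thm:index}. We always assume that $g$ is large. Let $L$ be the pullback of the Poincar\'e bundle along the graph of the polarization. It is symmetric, $\hat h$ is its canonical height, and $h^0(L^n)=(2n)^g$. Over $\CC$, every line bundle numerically equivalent to $L$ is the square of an ample bundle, so it is globally generated and has no higher cohomology. We put $\|P\|=\hat h(P)^{1/2}$.

Let $A_4\subseteq A(\QQ)$ be the subgroup of points which reduce to zero modulo $4$. The formal logarithm embeds it in $4\ZZ_2^g$, so it is torsion-free. Its index is at most $2^g|A(\FF_2)|\leq 12^g$.

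\begin{theorem}[Bost {\cite[\S4.2]{Bo1}, \cite[Theorem 4.10]{Bo2}}]\label{thm:bost}
Let $n\geq1$ and let $S\subset A(\QQ)$ be finite. There are a number field $F$, a semistable group scheme $\mathcal A/\OO_F$ with generic fibre $A_F$ to which the points of $S$ extend, and a hermitian line bundle $\mathcal L$ on $\mathcal A$ extending $L^n$, with translation invariant curvature, such that:
\begin{itemize}
\item[i)] for $P\in S$, the normalized Arakelov degree of $P^*\mathcal L$ is $n\hat h(P)$;
\item[ii)] $\mathcal E=\HH^0(\mathcal A,\mathcal L)$, with the $L^2$-norms for the Haar measures of mass one, is a semistable hermitian vector bundle of slope at least $-h_F(A)/2-O(g)$.
\end{itemize}
\end{theorem}

\begin{lemma}\label{lem:sup}
If $n\leq g$, then $\|s(x)\|\leq g^{O(g)}\|s\|_{L^2}$ for all $s\in\HH^0(A_\CC,L^n)$ and $x\in A(\CC)$.
\end{lemma}
\begin{proof}
Give the Lie algebra the norm defined by the Riemann form of $L^n$. The period lattice then has covolume $(2n)^g$. By Autissier's matrix lemma \cite[Th\'eor\`eme 1.1]{GR1}, every non-zero period satisfies $|\omega|^{-2}\leq14\max(1,h_F(A),\log g!)\leq g^2$. Hence a ball of radius $u$ contains at most $(1+2gu)^{2g}$ periods, and $\sum_\omega e^{-\pi|z+\omega|^2}\leq g^{O(g)}$ for all $z$. We have $\|s(x+z)\|^2=|\theta(z)|^2e^{-\pi|z|^2}$ with $\theta$ entire, so the mean value inequality gives
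\[
\|s(x)\|^2\leq 2^g\int_{\CC^g}\|s(x+z)\|^2e^{-\pi|z|^2}\,dz\leq(4n)^g\,g^{O(g)}\|s\|_{L^2}^2.\qedhere
\]
\end{proof}

\subsection{Extrapolation}

Set $N=\lceil g(\log g)^3\rceil$ and $\Xi=(\log g)^{4g}$. For a finite set $S\subset A(\QQ)$, let $w_n(S)$ be the rank of the evaluation map $\HH^0(A,L^n)\to\bigoplus_{P\in S}P^*L^n$. Let $U_n(S)\subseteq\HH^0(A,L^n)$ be the space of sections vanishing to order at least $N$ at every point of $S$.

\begin{lemma}\label{lem:fat}
We have $2\codim U_n(S)\leq\Xi\, w_{n+1}(S)$.
\end{lemma}
\begin{proof}
Let $D$ be the subscheme of $A$ defined by the $N$-th power of the maximal ideal of the origin. Its length $\lambda$ is at most $\binom{N+g}{g}$. Pull $L^n$ back along the sum map $A\times D\to A$, and push it forward to the first factor. We obtain a vector bundle $\mathcal P$ which is a successive extension of $\lambda$ copies of $L^n$. A section $s$ of $L^n$ gives a section of $\mathcal P$, which vanishes at $x$ exactly when $s$ vanishes to order at least $N$ at $x$.

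The bundle $\mathcal P^\vee\otimes L^{n+1}$ is a successive extension of copies of $L$. It is therefore globally generated, by a space of sections of dimension $2^g\lambda$. This gives $2^g\lambda$ linear maps $\HH^0(L^n)\to\HH^0(L^{n+1})$ such that $s\in U_n(S)$ if and only if all the images of $s$ vanish on $S$. Finally $2^{g+1}\lambda\leq 2(2e(1+N/g))^g\leq\Xi$.
\end{proof}

\begin{lemma}\label{lem:schwarz}
Let $\OO$ be the ring of integers of a finite extension of $\QQ_2$, with valuation $v$ normalized by $v(2)=1$. Let $G\in\OO[[2x_1,\dots,2x_a]]$ and $t\geq0$. Suppose that every class of $\ZZ_2^a$ modulo $2^t$ contains a zero of $G$ of order at least $N$. Then $v(G(x))\geq 2^tN$ for all $x\in\ZZ_2^a$.
\end{lemma}
\begin{proof}
For a non-zero power series $G'$ whose coefficients tend to zero, let $\bar G'$ be the reduction of $G'$ after dividing by a coefficient of least valuation, and put $\deg G'=\deg\bar G'$. This degree is invariant under translations by $\ZZ_2^a$. In particular, a zero of order at least $N$ in $\ZZ_2^a$ forces $\deg G'\geq N$.

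For $\xi\in\{0,1\}^a$, let $m_\xi$ be the multiplicity of $\bar G'$ at $\xi$. We claim that $G'(\xi+2x)$ has degree at most $m_\xi$. Indeed, after normalizing $G'$, one of its coefficients of degree $m_\xi$ has valuation $m_\xi$, and all those of higher degree have larger valuation. The Schwartz--Zippel lemma with multiplicities \cite{DKSS} states that $\sum_\xi m_\xi\leq2^{a-1}\deg G'$. Hence $m_\xi\leq\frac12\deg G'$ for some $\xi$.

Suppose $G\neq0$. Repeating this step $t$ times gives $\xi\in\ZZ^a$ such that $G(\xi+2^tx)$ has degree at most $2^{-t}\deg G$. Thus $\deg G\geq2^tN$. So $G$ has a coefficient of least valuation in degree at least $2^tN$, and this valuation is at least $2^tN$.
\end{proof}

\begin{proposition}\label{prop:extrap}
Let $\Lambda\subseteq A_4$ be a subgroup, $t\geq0$ and $1\leq n\leq g$. Let $S,S'\subset\Lambda$ be finite sets such that $S$ meets every class of $\Lambda/2^t\Lambda$ and $n\hat h(P)\leq2^tg$ for all $P\in S'$. Then
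\[
w_n(S')\leq\Xi\,w_{n+1}(S).
\]
\end{proposition}
\begin{proof}
Put $w=w_n(S')$. By Lemma \ref{lem:fat} it is enough to rule out $w>2\codim U_n(S)$, so assume this inequality. Shrink $S'$ to a set of $w$ points imposing independent conditions, and apply Theorem \ref{thm:bost} to it. Let $\mathcal Q$ be the quotient of $\mathcal E$ by the kernel of evaluation on $S'$. Evaluation induces a non-zero map $\delta:\det\mathcal Q\to\bigotimes_{P\in S'}P^*\mathcal L$. The semistability of $\mathcal E$ and the product formula give
\begin{equation}\label{eq:slope}
-w\left(\tfrac12h_F(A)+O(g)\right)\leq\widehat{\deg}\,\mathcal Q=\sum_{P\in S'}n\hat h(P)+\sum_v\frac{[F_v:\QQ_v]}{[F:\QQ]}\log\|\delta\|_v .
\end{equation}
At finite places $\|\delta\|_v\leq1$. At infinite places $\log\|\delta\|_v\leq O(wg\log g)$, by Lemma \ref{lem:sup} and Hadamard's inequality.

Let $v\mid2$. Trivialize $\mathcal L$ on the formal group at $v$, which is the base change of the formal group of $A$ over $\ZZ_2$. Choose a basis $b_1,\dots,b_a$ of $\Lambda$, with logarithms $u_i\in4\ZZ_2^g$. The terms of degree $j$ of the formal exponential have coefficients in $\frac1{j!}\ZZ_2$. Hence for $s\in\mathcal E\otimes\OO_{F_v}$, the series $s(\exp(\sum x_iu_i))$ lies in $\OO_{F_v}[[2x_1,\dots,2x_a]]$. Its value at $x\in\ZZ^a$ is $s(\sum x_ib_i)$. If moreover $s\in U_n(S)\otimes F_v$, then Lemma \ref{lem:schwarz} shows that all the values of $s$ on $\Lambda$ have valuation at least $2^tN$.

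Choose a basis of $\mathcal E\otimes\OO_{F_v}$ of which all but $\codim U_n(S)$ members lie in $U_n(S)\otimes F_v$. Every $w\times w$ minor of the evaluation matrix involves at least $w/2$ of these members, so $\log\|\delta\|_v\leq-\frac w2\,2^tN\log2$. Dividing \eqref{eq:slope} by $w$, we find
\[
\tfrac12\,2^tN\log2\leq2^tg+O(g(\log g)^2),
\]
which contradicts the definition of $N$.
\end{proof}

\subsection{Base loci and multiplier ideals}

In this subsection we work over $\CC$. For an ideal sheaf $\mathfrak a\neq0$ on $A$, let $\mathcal J(\mathfrak a)$ be its multiplier ideal and $Z(\mathfrak a)$ the subscheme defined by $\mathcal J(\mathfrak a)$. We use the following standard properties \cite[Chapter 9]{Laz}. The ideal $\mathcal J(\mathfrak a)$ contains $\mathfrak a$, increases with $\mathfrak a$, and commutes with \'etale pullback. If $\mathfrak a$ vanishes to order at least $g$ at $x$, then $x\in Z(\mathfrak a)$.

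\begin{lemma}\label{lem:coset}
Let $n=\nu^2$. If all the sections in a subspace $U\subseteq\HH^0(L^n)$ vanish on a translate $x+B$ of an abelian subvariety, then $\codim U\geq n^{\dim B}$.
\end{lemma}
\begin{proof}
For every $\alpha\in\mathrm{Pic}^0(A)$, global generation gives $\HH^1(\mathcal I_{\nu x}\otimes L\otimes\alpha)=0$. We have $[\nu]^*L\simeq L^n$, and $[\nu]_*\OO_A$ is a sum of elements of $\mathrm{Pic}^0(A)$. Hence $\HH^1(\mathcal I_{x+A[\nu]}\otimes L^n)=0$. So the points of $x+A[\nu]$ impose independent conditions on $\HH^0(L^n)$, and $n^{\dim B}$ of them lie on $x+B$.
\end{proof}

\begin{lemma}\label{lem:nadel}
Let $\mathfrak a$ be a sum of ideals of effective divisors numerically equivalent to $L^n$. Then $Z(\mathfrak a)$ has at most $(2n+8)^g$ irreducible components of maximal dimension.
\end{lemma}
\begin{proof}
Write $Z=Z(\mathfrak a)$, which we may assume non-empty, and $d=\dim Z$. Let $\phi:A'\to A$ be a log resolution, with $\mathfrak a\OO_{A'}=\OO(-E)$. The class $\phi^*L^n-E$ is nef, being represented by effective divisors without a common point. Kawamata--Viehweg vanishing and local vanishing then give $\HH^i(\mathcal J(\mathfrak a)\otimes L^j)=0$ for $i>0$ and $j>n$. So the Hilbert polynomial $P(j)=\chi(\OO_Z\otimes L^j)$ satisfies $0\leq P(j)\leq(2j)^g$ for integers $j>n$.

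Apply this to $[b]^*\mathfrak a$, for which $n$ becomes $nb^2$. By Riemann--Roch, the Hilbert polynomial of $[b]^{-1}Z$ is $b^{2g}P(j/b^2)$. As $b$ is arbitrary, $0\leq P(x)\leq(2x)^g$ for all real $x\geq n$. By Chebyshev's theorem, a monic polynomial takes a value of modulus at least $1$ on any interval of length $4$. The leading coefficient of $P$ is therefore at most $(2n+8)^g$.

This coefficient is at least $\sum_W(L^d\cdot W)/d!$, where $W$ runs over the components of dimension $d$. Each term is a positive integer, because $c_1(L)^d/d!$ belongs to $\HH^{2d}(A,\ZZ)=\wedge^{2d}\HH^1(A,\ZZ)$.
\end{proof}

\subsection{The covering radius}

The covering radius of a Euclidean lattice $\Lambda$ is the largest distance from a point of $\Lambda\otimes\RR$ to $\Lambda$. If it is at most $\mu$, then every class of $\Lambda/R\Lambda$ has a representative of norm at most $R\mu$.

\begin{proposition}\label{prop:cover}
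Let $\epsilon\in(0,1/4)$, and let $g$ be sufficiently large in terms of $\epsilon$. Then every thin subgroup $\Lambda\subseteq A_4$ of rank at least $\epsilon g$ has covering radius greater than $g^{1/4-\epsilon}$.
\end{proposition}
\begin{proof}
Suppose that the covering radius is at most $\mu=g^{1/4-\epsilon}$. Put $\eta=\epsilon^2/5$ and $n=\lfloor g^{\eta/2}\rfloor^2$, and fix an integer $q$ with $2^{-q}\leq\eta$.

\emph{Step 1: sections vanishing on a large ball.} Set
\[
\rho_*=\frac{g}{4n\mu},\qquad\rho_0=\mu,\qquad\rho_{j+1}=\sqrt{\rho_j\rho_*}.
\]
Let $S_0=\{0\}$, and for $j\geq1$ let $S_j=\{P\in\Lambda:\|P\|\leq\rho_j\}$. Define $t_j\geq0$ by $2^{t_j}\leq\rho_j/\mu<2^{t_j+1}$. Then $S_j$ meets every class of $\Lambda/2^{t_j}\Lambda$, and every $P\in S_{j+1}$ satisfies $2n\hat h(P)\leq g\rho_j/2\mu\leq2^{t_j}g$. We may thus apply Proposition \ref{prop:extrap} successively in degrees $n+q,\dots,n+1$. This gives $w_{n+1}(S_q)\leq\Xi^q$. By Lemma \ref{lem:fat}, the space $U=U_n(S_q)$ satisfies
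\[
\codim U\leq\Xi^{q+1}\leq n^{\eta g}.
\]
Hence $U\neq0$, and by Lemma \ref{lem:coset} its base locus contains no translate of an abelian subvariety of dimension greater than $\eta g$. Note also that
\begin{equation}\label{eq:radius}
\rho_q=\rho_*(\mu/\rho_*)^{2^{-q}}\geq\tfrac14\,g^{3/4+\epsilon-2\eta}.
\end{equation}

\emph{Step 2: choice of translations.} Let $R=\lfloor g^\epsilon\rfloor$, and let $\Sigma$ be a set of representatives of $\Lambda/R\Lambda$ of norm at most $g^{1/4}$. Put $\delta=2g^{1/4}$. Starting from the base ideal $\mathfrak a_0$ of $U$, we choose $\sigma_1,\dots,\sigma_g\in\Sigma-\Sigma$ and put
\[
\mathfrak a_j=\mathfrak a_{j-1}+\tau_{\sigma_j}^*\mathfrak a_{j-1},\qquad Z_j=Z(\mathfrak a_j)\subseteq Z_{j-1}\cap(Z_{j-1}-\sigma_j),
\]
where $\tau_\sigma$ is translation by $\sigma$. At the same time we choose $\sigma_j'\in\Lambda\otimes\RR$ with $\|\sigma'_j\|\leq\delta$ and $\|\sigma_j-\sigma'_j\|\leq\delta/g$. We require that:
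\begin{itemize}
\item[a)] $\dim Z_j<\dim Z_{j-1}$, unless $Z_{j-1}$ is empty;
\item[b)] the operator $Q_j(x)=\sum_{i\leq j}\langle x,\sigma'_i\rangle\sigma'_i$ on $\Lambda\otimes\RR$ has norm at most $\delta^2(1+1/\eta)$.
\end{itemize}

Suppose that the first $j-1$ choices have been made. If $Z_{j-1}$ is empty, take $\sigma_j=\sigma_j'=0$. Otherwise, let $E$ be the sum of the eigenspaces of $Q_{j-1}$ with eigenvalue greater than $\delta^2/\eta$. The trace of $Q_{j-1}$ is at most $g\delta^2$, so $\dim E\leq\eta g$. By the pigeonhole principle, there is a subset $\Sigma'\subseteq\Sigma$ whose orthogonal projection to $E$ has diameter at most $\delta/g$, with
\[
|\Sigma'|\geq R^{\epsilon g}(5g)^{-\eta g}.
\]
Fix $P_0\in\Sigma'$.

Condition a) can fail for $\sigma_j=\sigma$ only if $W+\sigma=W'$ for two components $W,W'$ of $Z_{j-1}$ of maximal dimension. By Lemma \ref{lem:nadel}, these $\sigma$ lie in at most $(2n+8)^{2g}$ cosets of stabilizers of such components. The stabilizers have dimension at most $\eta g$, since $Z_{j-1}$ is contained in the base locus of $U$. As $\Lambda$ is thin, each of them meets $\Lambda$ in a group of rank at most $\eta g$. So each coset contains at most $R^{\eta g}$ elements of $\Sigma'-P_0$. Since $\epsilon(\epsilon-\eta)>3\eta$, we have $|\Sigma'|>(2n+8)^{2g}R^{\eta g}$, and some $\sigma_j\in\Sigma'-P_0$ satisfies a).

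Let $\sigma'_j$ be the projection of $\sigma_j$ to $E^\perp$. Then $Q_j$ agrees with $Q_{j-1}$ on $E$, preserves $E^\perp$, and has norm at most $\delta^2/\eta+\delta^2$ there. This proves b).

\emph{Step 3: the contradiction.} Since $\dim Z_0<g$, condition a) shows that $Z_g$ is empty. On the other hand, $\mathfrak a_g$ is the sum of the ideals $\tau_P^*\mathfrak a_0$, where $P=\sum_{i\in I}\sigma_i$ and $I\subseteq\{1,\dots,g\}$. The Gram matrix of the $\sigma'_i$ has the same norm as $Q_g$, so b) gives
\[
\|P\|\leq\delta\sqrt{g(1+1/\eta)}+\delta=O_\epsilon(g^{3/4}).
\]
By \eqref{eq:radius}, all these points lie in $S_q$. Thus $\mathfrak a_g$ vanishes to order at least $N\geq g$ at the origin, and $0\in Z_g$.
\end{proof}

To pass from covering radii to indices, recall that a Euclidean lattice of covolume $1$ is \emph{semistable} if all its sublattices have covolume at least $1$. The term is extended to other lattices by scaling. Regev and Stephens-Davidowitz \cite{RS} proved that a semistable lattice of rank $a$ and covolume $1$ has covering radius $O(\sqrt a\log2a)$.

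\begin{proof}[Proof of Theorem \ref{thm:index}]
Let $I$ be the order to be bounded, and put $X=m/(\beta g^{1/4+\epsilon})\geq1$. For $x\in\RR^M$ write $y(x)=\sum x_iy_i$, and define a Euclidean norm by $|x|^2=\sum x_i^2+\beta^{-2}\|y(x)\|^2$. Every sublattice of $\ZZ^M$ has covolume at least $1$. The inequality $\det(1+Q)\leq e^{\mathrm{tr}\,Q}$ for positive matrices shows that $\ZZ^M$ has covolume at most $e^{g/2}$. The lattice $\Gamma=\{x\in\ZZ^M:y(x)\in mA_4\}$ has index at most $12^gI$, hence covolume at most $20^gI$.

The Harder--Narasimhan filtration of $\Gamma$ has semistable graded pieces, along which the quantity $\mathrm{covol}^{1/\mathrm{rank}}$ increases. Let $\Gamma'$ be the step made of the pieces for which this quantity is at most $X$, and let $a$ be its rank. Then
\[
20^gI\geq\mathrm{covol}(\Gamma)\geq X^{M-a}.
\]
The square of the covering radius is subadditive along a filtration, so $\Gamma'$ has covering radius $O(X\sqrt g\log g)$. The map $x\mapsto y(x)/m$ sends $\Gamma'$ isomorphically onto a thin subgroup of $A_4$, and multiplies norms by at most $\beta/m$. This subgroup has covering radius $O(g^{1/4-\epsilon}\log g)$. Proposition \ref{prop:cover}, applied with $\epsilon/2$, gives $a<\epsilon g$.
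\end{proof}

\section{Heegner divisors modulo $p$}

We now apply Theorem \ref{thm:index} to $J=J_0(p)$, which has dimension $g=p/12+O(1)$. It has good reduction at $2$, and $h_F(J)\ll g\log p$ by Ullmo \cite{Ul}.

Let $\Delta<0$ be a discriminant with $(\frac\Delta p)=1$, and write $p\OO_\Delta=\mathfrak p\bar{\mathfrak p}$ in the order $\OO_\Delta$ of discriminant $\Delta$. A \emph{Heegner point} of discriminant $\Delta$ is a point $(E,C)$ of $X_0(p)$ with $\mathrm{End}(E)\simeq\OO_\Delta$ and $C\in\{E[\mathfrak p],E[\bar{\mathfrak p}]\}$. These points form a single Galois orbit, whose residue field is the ring class field of $\OO_\Delta$. Let $P_\Delta$ be their sum, and let $Q_\Delta\in J(\QQ)$ be the class of $P_\Delta-\deg(P_\Delta)\infty$. For a discriminant $D$ of the same kind, put
\[
y_D=\sum_{\Delta c^2=D}\frac{2}{|\OO_\Delta^\times|}\,Q_\Delta .
\]
In $J(\QQ)\otimes\RR$ this class is fixed by the Atkin--Lehner involution, so only newforms of sign $-1$ contribute to it.

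We need the theorem of Gross--Kohnen--Zagier \cite{GKZ} for all discriminants. This form of it rests on Borcherds' work \cite{Bor}, and is given in \cite[Theorem 1.5 and \S7]{BY} and \cite[\S7]{BO}.

\begin{theorem}\label{thm:gkz}
Let $h\in S_2(\Gamma_0(p))$ be a newform of sign $-1$. Let
\[
G_h=\sum_{\mu\bmod 2p}\ \sum_{D\equiv\mu^2\ (4p),\ D<0}b_h(D)\,q^{|D|/4p}\,\mathfrak e_\mu
\]
be the corresponding cuspidal eigenform of weight $3/2$ for the Weil representation on $\CC[\ZZ/2p\ZZ]$, with real coefficients. There is an $h$-isotypic element $y_h\in J(\QQ)\otimes\RR$ such that the $h$-component of $y_D$ is $b_h(D)y_h$ for all $D$, and
\[
\langle y_h,y_h\rangle_{\mathrm{NT}}=\frac{2\sqrt p}{\pi\|G_h\|^2}\,L'(h,1).
\]
Here $\|G_h\|$ is the Petersson norm on $\SL_2(\ZZ)\backslash\mathcal H$.
\end{theorem}

\begin{proposition}\label{prop:weight2}
The points $Q_\Delta$ with $\Delta<-4$ span a subspace of $J(\QQ)/pJ(\QQ)$ of dimension at least $(7/384-o(1))p$.
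\end{proposition}
\begin{proof}
Let $M$ be the number of forms $h$ of sign $-1$ with $L'(h,1)\neq0$. By \cite{KMV}, $M\geq(7/16-o(1))g$.

Let $G$ be a linear combination of the $G_h$ whose coefficients vanish for $|D|\leq p/2$. All its exponents exceed $1/8$. The Weil representation is unitary, so $|G/\eta^3|^2$, with $\eta$ the Dedekind function, is an $\SL_2(\ZZ)$-invariant subharmonic function tending to zero at the cusp. Hence $G=0$. As the $G_h$ are linearly independent, the $y_D$ with $|D|\leq p/2$ span the $M$-dimensional space $\bigoplus_h\RR y_h$. Choose a basis $y_1,\dots,y_M$ of it among the corresponding points $6y_D\in J(\QQ)$.

By Ribet \cite{Ri1}, $\mathrm{End}(J_\CC)\otimes\QQ$ is the Hecke algebra. So an abelian subvariety $B$ of $J_\CC$ is defined over $\QQ$ and corresponds to a set of $\dim B$ newforms. It follows that the $y_i$ generate a thin subgroup.

The strip $|\mathrm{Re}\,z|\leq1/2$, $\mathrm{Im}\,z\geq1$ lies in the standard fundamental domain. Parseval's identity on it gives $\sum_{|D|\leq p/2}b_h(D)^2\ll\|G_h\|^2$. Therefore, for every $\epsilon>0$,
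\[
\sum_i\hat h(y_i)\ll\sqrt p\,\sum_hL'(h,1)\ll_\epsilon p^{3/2+\epsilon}.
\]
The last step is the usual consequence of the approximate functional equation and the large sieve for cusp forms \cite[Chapters 7 and 26]{IK}.

Apply Theorem \ref{thm:index} with $m=p$ and $\beta=p^{1/4+\epsilon}$, for small $\epsilon$. The $y_i$ span a subspace of $J(\QQ)/pJ(\QQ)$ of dimension at least $(1/2-2\epsilon)(M-\epsilon g)-o(g)$. Discarding $\Delta=-3,-4$ loses at most two dimensions. Since $\epsilon$ is arbitrary and $\frac12\cdot\frac7{16}\cdot\frac1{12}=\frac7{384}$, the result follows.
\end{proof}

\section{Heegner cycles and a congruence with weight two}

In this section we define integral Heegner classes of weight $k=2r+2$ and reduce them to the points $Q_\Delta$. We assume from now on that $p>k$.

\subsection{An Iwahori lattice}

Let $Y/\ZZ[1/3p]$ be the affine curve classifying elliptic curves $E$ with a subgroup $C$ of order $p$ and a full level $3$ structure. The group $G=\GL_2(\ZZ/3\ZZ)$ has order prime to $p$, and $Y/G=Y_0(p)$. Let $\mathcal T$ be the $p$-adic Tate module of the universal curve, and let $\mathcal T'\subset\mathcal T$ be the preimage of $C$. Using the product in the symmetric algebra of $\mathcal T$, define the lisse sheaf
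\[
\mathcal M=(\Sym^r\mathcal T'\cdot\Sym^r\mathcal T)\otimes(\wedge^2\mathcal T)^{-r}.
\]
Choose a basis $e_1,e_2$ of a stalk of $\mathcal T$ with $\mathcal T'=\langle e_1,pe_2\rangle$. The stalk of $\mathcal M$ then has the basis
\[
m_i=p^{\max(0,-i)}\,\frac{e_1^{r+i}e_2^{r-i}}{(e_1\wedge e_2)^r},\qquad-r\leq i\leq r.
\]
Under a substitution $e_1\mapsto ae_1+pce_2$, $e_2\mapsto be_1+de_2$, the coefficient of $m_0$ in the image of $m_i$ is congruent modulo $p$ to $1$ if $i=0$, and to $0$ otherwise. Taking the coefficient of $m_0$ therefore defines a morphism of sheaves
\[
\pi:\mathcal M\longrightarrow\FF_p,
\]
compatible with isogenies of degree prime to $p$. Set
\[
H=\HH^1(Y_{\bar\QQ},\mathcal M(1))^G,\qquad H_0=\HH^1(Y_{\bar\QQ},\mu_p)^G=\HH^1(Y_0(p)_{\bar\QQ},\mu_p).
\]
The induced map $\pi:H\to H_0$ commutes with $G_\QQ$ and with the Hecke operators $T_\ell$ for $\ell\nmid3p$.

The space $H\otimes\bar\QQ_p$ is the direct sum of an Eisenstein part, of one copy of $V_f$ for each newform $f$ of weight $k$ and level $p$, and of two copies of $V_f$ for each newform of weight $k$ and level $1$. In our normalization $T_\ell$ acts on $V_f$ by $a_\ell(f)/\ell^r$, and on the Eisenstein part by $\ell^{-r}+\ell^{r+1}$.

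\begin{lemma}\label{lem:free}
The module $H$ is torsion-free.
\end{lemma}
\begin{proof}
It suffices to show that $\mathcal M/p\mathcal M$ has no geometric invariants. The geometric monodromy group is the stabilizer of $\mathcal T'$ in $\SL_2(\ZZ_p)$. The matrix $\mathrm{diag}(a,a^{-1})$ multiplies $m_i$ by $a^{2i}$. Since $2r<p-1$, an invariant is a multiple of $m_0$. But $e_2\mapsto e_1+e_2$ sends $m_0$ to $m_0+rm_1+\cdots\neq m_0$.
\end{proof}

\subsection{Heegner classes}

Let $x=(E,E[\mathfrak p])$ be a Heegner point of discriminant $\Delta<-4$, rational over a number field $F$. Choose generators $e_1$ of $T_{\mathfrak p}E$ and $e_2$ of $T_{\bar{\mathfrak p}}E$. The vector
\[
v_x=\frac{(e_1e_2)^r}{(e_1\wedge e_2)^r}
\]
depends only on this ordered pair of lines. It defines an $F$-rational, $G$-invariant section of $\mathcal M$ over the preimage of $x$ in $Y$. It is preserved by isogenies of degree prime to $p$, and $\pi(v_x)=1$.

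The Gysin map sends $v_x$ to a class in the continuous cohomology group $\HH^2(Y_F,\mathcal M(1))^G$. Since $Y$ is affine, the Hochschild--Serre spectral sequence turns it into a class $\kappa(x)\in\HH^1(F,H)$. Taking $F=\QQ(x)$, we put
\[
\kappa_\Delta=\cor_{F/\QQ}\,\kappa(x)\in\HH^1(\QQ,H).
\]

\begin{proposition}\label{prop:cong}
The Kummer map induces an injection $J(\QQ)/pJ(\QQ)\hookrightarrow\HH^1(\QQ,H_0)$, which sends $Q_\Delta$ to $\pm\pi(\kappa_\Delta)$.
\end{proposition}
\begin{proof}
There is an exact sequence $0\to J[p]\to H_0\to\FF_p\to0$. The kernel of $\HH^1(\QQ,J[p])\to\HH^1(\QQ,H_0)$ is generated by the Kummer class of $(0)-(\infty)$. This class vanishes, because the order of $(0)-(\infty)$ divides $p-1$. Since $\pi(v_x)=1$, the class $\pi(\kappa_\Delta)$ comes from the cycle class of $P_\Delta$ on $Y_0(p)$. This is the restriction of the cycle class of $P_\Delta-\deg(P_\Delta)\infty$ on $X_0(p)$. On divisors of degree zero, the \'etale Abel--Jacobi map is the Kummer map up to sign.
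\end{proof}

\begin{proposition}\label{prop:cycle}
Let $V_f$ be a cuspidal summand of $H\otimes\bar\QQ_p$.
\begin{itemize}
\item[i)] The image of $\kappa(x)$ in $\HH^1(F,V_f)$ is a multiple of the Abel--Jacobi image of the Heegner cycle above $x$. It belongs to $\Hf(F,V_f)$.
\item[ii)] If $f$ has level $p$ and $\kappa_\Delta$ has non-zero image in $\HH^1(\QQ,V_f)$, then $f$ has sign $-1$.
\end{itemize}
\end{proposition}
\begin{proof}
The Heegner cycle lies on the Kuga--Sato variety of full level $3p$. It is obtained by applying Scholl's projector \cite{Sc} to the cycles $(\Gamma_{\sqrt\Delta}-\Gamma_{-\sqrt\Delta})^r$ in the fibres $E^{2r}$ above $x$, where $\Gamma$ denotes a graph. Its class in a fibre is a non-zero vector of $\mathcal M\otimes\QQ_p$ fixed by the CM torus, hence a non-zero multiple of $v_x$. Its Abel--Jacobi image is computed from this class by the Gysin map \cite[Chapter II]{Ne2}.

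At places above $p$, Abel--Jacobi images lie in $\HH^1_{\mathtt g}$ \cite[Theorem B]{NN}. The Weil--Deligne representation of $V_f$ at $p$ is pure of weight $-1$ \cite{Sa}, so $\HH^1_{\mathtt g}=\Hf$ over every finite extension of $\QQ_p$. At the other finite places the local cohomology of $V_f$ vanishes. This proves i).

The Atkin--Lehner involution $w$ preserves $P_\Delta$ and exchanges the two CM lines. Hence $w\kappa_\Delta=(-1)^r\kappa_\Delta$ in $\HH^1(\QQ,H\otimes\QQ_p)$. In the situation of ii), the eigenvalue of $w$ on $f$ is thus $w_f=(-1)^r$, and the sign $(-1)^{r+1}w_f$ equals $-1$.
\end{proof}

\section{The Euler system and the Selmer group}

Nekov\'a\v r's theorem \cite{Ne1} assumes that $p$ does not divide the level, so we prove here the version that we need. The argument is Kolyvagin's, as presented in \cite{Gr,Ne1}. We add one condition on the auxiliary primes, which removes the need for any local computation at $p$.

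\begin{theorem}\label{thm:koly}
Let $V_f$ be a cuspidal summand of $H\otimes\bar\QQ_p$ whose residual image contains a conjugate of $\SL_2(\FF_p)$. If the image $\kappa$ of some $\kappa_\Delta$ in $\Hf(\QQ,V_f)$ is non-zero, then $\kappa$ spans $\Hf(\QQ,V_f)$.
\end{theorem}

The projection to $V_f$ is defined over a finite extension of $\QQ_p$, with ring of integers $\OO$ and uniformizer $\varpi$. Let $T$ be the image of $H\otimes\OO$. It is unramified outside $p$ and carries a perfect alternating pairing $[\,,]:T\times T\to\OO(1)$. We write $a_\ell=a_\ell(f)/\ell^r$, and $\iota$ for a complex conjugation. For weight reasons, every class with coefficients in $T$ is unramified away from $p$. Since $\SL_2(\FF_p)$ is perfect, $T/\varpi T$ remains irreducible over every solvable extension of $\QQ$.

\subsection{The Euler system relations}

Let $K=\QQ(\sqrt\Delta)$, and let $n$ be a square-free product of primes $\ell\nmid3p\Delta$ inert in $K$. Let $K_n$ be the ring class field of $\OO_{\Delta n^2}$. Then $\Gal(K_n/K_1)=\prod_{\ell\mid n}G_\ell$, where $G_\ell=\langle\sigma_\ell\rangle$ is cyclic of order $\ell+1$. Let $x_n$ be the Heegner point given by $\CC/\OO_{\Delta n^2}$ and its $\mathfrak p$-torsion, and let $z_n\in\HH^1(K_n,T)$ be the image of $\kappa(x_n)$. Thus $\kappa=\cor_{K_1/\QQ}z_1$.

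Let $\ell\nmid n$ be another such prime. The prime of $K$ above $\ell$ splits completely in $K_n$, and its factors are totally ramified in $K_{n\ell}$. Given a place of $\bar\QQ$ above $\ell$, we write $\Fr\in G_\QQ$ for an arithmetic Frobenius, $\varphi=\Fr^2$, and $\tau$ for an element of inertia which generates its tame quotient and maps to $\sigma_\ell$. Evaluation at $\varphi$ identifies the unramified local classes with $T/(\varphi-1)T$.

\begin{proposition}\label{prop:euler}
We have $\cor_{K_{n\ell}/K_n}z_{n\ell}=a_\ell z_n$. For every $\gamma\in G_K$, we have $(\gamma z_{n\ell})(\varphi)=\Fr\,(\gamma z_n)(\varphi)$ in $T/(\varphi-1)T$.
\end{proposition}
\begin{proof}
The conjugates of $x_{n\ell}$ over $K_n$ are the $\ell+1$ points which are $\ell$-isogenous to $x_n$, and the isogenies preserve the vectors $v_x$. This gives the first relation.

The point $\gamma x_n$ has supersingular reduction at $\ell$, so its isogeny to $\gamma x_{n\ell}$ reduces to the Frobenius isogeny. The reduction of $\gamma x_{n\ell}$, together with its vector, is therefore the Frobenius conjugate of that of $\gamma x_n$. The curve $Y$ has a smooth compactification over $\ZZ_\ell$ with \'etale boundary, along which $\mathcal M$ is tame. So the formation of $H$ and of the classes $\kappa(x)$ commutes with reduction modulo $\ell$, and the second relation follows.
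\end{proof}

\subsection{Kolyvagin cohomology classes}

The group $\HH^1(\QQ,T)$ is torsion-free. Fix $m$ such that $\kappa\notin p^m\HH^1(\QQ,T)$, and put $\bar T=T/p^mT$. The eigenspaces $\bar T^\pm$ of $\iota$ are free of rank one over $\OO/p^m$. Let $\alpha$ generate the least principal power of $\mathfrak p$ in $\OO_\Delta$. Set $u=\alpha/\bar\alpha$ and $\Omega=K(\bar T,u^{1/p^m})$. This field contains $\mu_{p^m}$ and is Galois over $\QQ$.

\begin{definition}
A prime $\ell\nmid3p\Delta$ is a \emph{Kolyvagin prime} if, for a suitable place above $\ell$, which we then fix, $\Fr$ acts on $\Omega$ as $\iota$.
\end{definition}

Such a prime is inert in $K$ and satisfies $\ell+1\equiv a_\ell\equiv0\pmod{p^m}$. Moreover $u$ is a $p^m$-th power in $\FF_{\ell^2}^\times$, hence also in its subgroup of elements of norm one. Class field theory identifies this subgroup with $G_\ell$, and the Frobenius of any prime of $K_1$ above $p$ with $u^{\pm1}$. So these Frobenius elements are $p^m$-th powers in $G_\ell$.

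\begin{lemma}\label{lem:cheb}
Let $s^\pm\in\HH^1(K,\bar T)^\pm$. There are infinitely many Kolyvagin primes for which, for both signs, $s^\pm(\varphi)\in\bar T^\pm$ has the same annihilator as $s^\pm$.
\end{lemma}
\begin{proof}
Some element of the second derived group of $G_K$ acts as $-1$ on $T/\varpi T$. A suitable $p$-power of it acts as $-1$ on $\bar T$ and trivially on $K(\mu_{p^m},u^{1/p^m})$. It is thus central in $\Gal(\Omega/K)$, whence $\HH^1(\Omega/K,\bar T)=0$. So restriction to $G_\Omega$ is injective on $\HH^1(K,\bar T)$.

The $\OO$-span of $s^\pm(G_\Omega)$ is $G_K$-stable, so it has the form $\varpi^j\bar T$. Hence the $\gamma\in G_\Omega$ for which $(1\pm\iota)s^\pm(\gamma)$ has a larger annihilator than $s^\pm$ lie in a proper subgroup. Choose $\gamma$ outside both subgroups. By Chebotarev's theorem, there are infinitely many $\ell$ for which $\Fr$ acts as $\iota\gamma$ on the extension of $\Omega$ cut out by $s^+$ and $s^-$. For these primes $s^\pm(\varphi)=s^\pm((\iota\gamma)^2)=(1\pm\iota)s^\pm(\gamma)$.
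\end{proof}

Let $n$ be a square-free product of Kolyvagin primes. Put $D_\ell=\sum_{i=0}^\ell i\sigma_\ell^i$ and $D_n=\prod_{\ell\mid n}D_\ell$. Since $(\sigma_\ell-1)D_\ell=\ell+1-\sum_i\sigma_\ell^i$, Proposition \ref{prop:euler} shows that $D_nz_n$ is $\Gal(K_n/K_1)$-invariant modulo $p^m$. As $\HH^0(K_n,\bar T)=0$, it is the restriction of a unique class $d_n\in\HH^1(K_1,\bar T)$. Define
\[
c_n=\cor_{K_1/K}\,d_n\in\HH^1(K,\bar T).
\]
In particular, $(1+\iota)c_1$ is the image of $\kappa$.

\begin{proposition}\label{prop:local}
The classes $c_n$ have the following properties.
\begin{itemize}
\item[i)] $c_n$ is unramified away from $np$.
\item[ii)] For $v\mid p$, the localization of $c_n$ lies in the image of $\Hf(K_v,T)$.
\item[iii)] At a Kolyvagin prime $\ell\nmid n$, we have $c_{n\ell}(\tau)=\iota\, c_n(\varphi)$.
\end{itemize}
\end{proposition}
\begin{proof}
Part i) holds because $z_n$ and $K_n/K_1$ are unramified away from $np$.

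For ii), let $K'_n/K_1$ be the largest subextension of $K_n/K_1$ of exponent dividing $p^m$. The primes above $p$ split completely in it, by our choice of Kolyvagin primes. We have
\[
D_\ell\equiv\Big(\sum_{0\leq i<p^m}i\sigma_\ell^i\Big)\Big(\sum_{0\leq j<(\ell+1)/p^m}\sigma_\ell^{jp^m}\Big)\pmod{p^m}.
\]
So the restriction of $d_n$ to $K_n'$ is the reduction of an integral combination of conjugates of $\cor_{K_n/K'_n}z_n$. By Proposition \ref{prop:cycle}, the localization of $d_n$ at a place $v'\mid p$ of $K_1$ therefore comes from $\Hf(K_{1,v'},T)$. Corestriction preserves this property.

For iii), let $\mathcal N$ be the sum of a set of representatives of $\Gal(K_1/K)$ in $G_K$. Put $z=\mathcal ND_nz_{n\ell}$ and $z'=\mathcal ND_nz_n$. Choose cocycles for these classes, and let $t,t'\in T$ be their values at $\varphi$. By Proposition \ref{prop:euler}, $t=\Fr\,t'+(\varphi-1)t''$ for some $t''\in T$.

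By Shapiro's lemma, $z$ corresponds to a cocycle $Z:G_{K_n}\to T\otimes\ZZ[G_\ell]$. Since $z$ is unramified at $\ell$, we may change $Z$ by a coboundary so that $Z(\tau)=0$ and $Z(\varphi)=t\otimes\sum_i\sigma_\ell^i$. The augmentation of $Z$ represents $\cor\,z$, so it equals $a_\ell z'+\partial b$ for some $b\in T$. Evaluate at $\varphi$ and use $\Fr^2-a_\ell\Fr+\ell=0$:
\[
(\varphi-1)b=(\ell+1)t-a_\ell t'=(\varphi-1)\big(\ell\,\Fr^{-1}t'+(\ell+1)t''\big).
\]
The operator $\varphi-1$ is injective on $T$, so $b\equiv-\iota t'\pmod{p^m}$.

Modulo $p^m$, the cocycle $Z-\partial(b\otimes1)$ takes values in the kernel of the augmentation. On this kernel the map $\sum t_i\otimes\sigma_\ell^i\mapsto\sum it_i$ is equivariant. Composing, we obtain a cocycle $\xi:G_{K_n}\to\bar T$ with $\xi(\tau)=-b$, whose restriction to $K_{n\ell}$ represents $D_\ell z$. Thus $\xi$ represents the restriction of $c_{n\ell}$ to $K_n$, while $z'$ reduces to that of $c_n$. This gives $c_{n\ell}(\tau)=-b=\iota\,c_n(\varphi)$.
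\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:koly}]
The module $\Hf(\QQ,T)$ is free and saturated in $\HH^1(\QQ,T)$, so its reduction modulo $p^m$ embeds in $\HH^1(K,\bar T)^+$. Suppose that its rank is at least $2$.

By Lemma \ref{lem:cheb}, choose a Kolyvagin prime $\ell$ with $\kappa(\varphi)\neq0$. Put $s^-=(1-\iota)c_\ell$. Conjugation by $\Fr$ raises tame inertia to the power $\ell\equiv-1\pmod{p^m}$. Proposition \ref{prop:local} iii) then gives
\[
s^-(\tau)=(1+\iota)c_\ell(\tau)=(1+\iota)c_1(\varphi)=\kappa(\varphi)\neq0.
\]
Evaluation at $\varphi$ maps $\Hf(\QQ,T)$ to $\bar T^+\simeq\OO/p^m$. As the rank is at least $2$, its kernel contains a class $s$ which is not divisible by $\varpi$. The image of $s$ in $\HH^1(K,\bar T)$ is locally trivial at $\ell$.

Apply Lemma \ref{lem:cheb} to $s$ and $s^-$. We get a Kolyvagin prime $\ell'\neq\ell$, with elements $\varphi'$ and $\tau'$, such that $s(\varphi')$ generates $\bar T^+$ and $s^-(\varphi')\neq0$. By global reciprocity, the local Tate pairings of $s$ with $c_{\ell\ell'}$ have sum zero. They vanish away from $p\ell\ell'$ by Proposition \ref{prop:local} i), and at $\ell$ by the choice of $s$. They vanish above $p$ by Proposition \ref{prop:local} ii), since $\Hf(K_v,T)$ is isotropic \cite[Proposition 3.8]{BK}. So the pairing at $\ell'$ vanishes too, which means that
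\[
[s(\varphi'),c_{\ell\ell'}(\tau')]=0.
\]
Since $s(\varphi')$ generates $\bar T^+$, this forces $c_{\ell\ell'}(\tau')\in\bar T^+$. But Proposition \ref{prop:local} iii) gives $(1-\iota)c_{\ell\ell'}(\tau')=-s^-(\varphi')\neq0$, a contradiction.
\end{proof}

\section{Main result}

We keep the even weight $k\geq4$ fixed and let the prime $p$ tend to infinity. The following statement implies Theorem \ref{thm:main}, in view of Proposition \ref{prop:cycle}.

\begin{theorem}
For at least $(7/384-o(1))p$ newforms $f\in S_k(\Gamma_0(p))$, the group $\Hf(\QQ,V_f)$ is one-dimensional and is spanned by the image of some class $\kappa_\Delta$.
\end{theorem}
\begin{proof}
Let $\mathbb T$ be the $\ZZ_p$-algebra generated by the operators $T_\ell$, $\ell\nmid3p$, acting on $H\oplus H_0$. Let $e\in\mathbb T$ be the sum of the idempotents of the maximal ideals in the support of $J[p]$.

Let $\bar\rho$ be the residual representation attached to one of these ideals. It is irreducible, because the Eisenstein primes of $J$ divide $p-1$ \cite{Maz}. Its restriction to a decomposition group at $p$ is an extension of an unramified character by its cyclotomic twist. If the image of $\bar\rho$ had order prime to $p$, this extension would split and $\bar\rho$ would be finite at $p$. By Mazur's principle \cite[Theorem 6.1]{Ri2}, $\bar\rho$ would then arise in weight $2$ and level $1$, which is impossible. By Dickson's classification, its image contains a conjugate of $\SL_2(\FF_p)$.

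It follows that $e$ kills the Eisenstein part of $H\otimes\bar\QQ_p$, and that $eH\otimes\bar\QQ_p$ is a direct sum of representations $V_f$ to which Theorem \ref{thm:koly} applies. It also follows, using Lemma \ref{lem:free}, that $eH/peH$ has no $G_\QQ$-invariants and that $\HH^1(\QQ,eH)$ is torsion-free.

By Proposition \ref{prop:weight2}, there are $d\geq(7/384-o(1))p$ discriminants $\Delta_i<-4$ for which the $Q_{\Delta_i}$ are independent in $J(\QQ)/pJ(\QQ)$. The idempotent $e$ acts as the identity on $J[p]$. So Proposition \ref{prop:cong} shows that the classes $\pi(e\kappa_{\Delta_i})$ are independent over $\FF_p$. As $\HH^1(\QQ,eH)$ is torsion-free, any $\ZZ_p$-linear relation among the $e\kappa_{\Delta_i}$ could be divided by $p$ until one coefficient is a unit. There is therefore no such relation, and these classes span a $d$-dimensional subspace of $\HH^1(\QQ,eH)\otimes\bar\QQ_p$.

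By Theorem \ref{thm:koly}, the projection of this subspace to the cohomology of a summand $V_f$ is either zero, or a line equal to $\Hf(\QQ,V_f)$. The second case must occur for at least $d$ summands. At most $2\dim S_k(\SL_2(\ZZ))$ of them come from level $1$, and the others belong to distinct newforms of level $p$.
\end{proof}

\begin{thebibliography}{DKSS}
\small

\bibitem[AS]{AS} A. Ash and G. Stevens, \emph{Modular forms in characteristic $\ell$ and special values of their $L$-functions}, Duke Math. J. 53 (1986).

\bibitem[BK]{BK} S. Bloch and K. Kato, \emph{$L$-functions and Tamagawa numbers of motives}, The Grothendieck Festschrift I, Birkh\"auser, 1990.

\bibitem[Bom]{Bom} E. Bombieri, \emph{Algebraic values of meromorphic maps}, Invent. Math. 10 (1970).

\bibitem[Bor]{Bor} R. Borcherds, \emph{The Gross--Kohnen--Zagier theorem in higher dimensions}, Duke Math. J. 97 (1999).

\bibitem[Bo1]{Bo1} J.-B. Bost, \emph{P\'eriodes et isog\'enies des vari\'et\'es ab\'eliennes sur les corps de nombres}, S\'eminaire Bourbaki 795, Ast\'erisque 237 (1996).

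\bibitem[Bo2]{Bo2} J.-B. Bost, \emph{Intrinsic heights of stable varieties and abelian varieties}, Duke Math. J. 82 (1996).

\bibitem[BO]{BO} J. H. Bruinier and K. Ono, \emph{Heegner divisors, $L$-functions and harmonic weak Maass forms}, Ann. of Math. 172 (2010).

\bibitem[BY]{BY} J. H. Bruinier and T. Yang, \emph{Faltings heights of CM cycles and derivatives of $L$-functions}, Invent. Math. 177 (2009).

\bibitem[CH]{CH} F. Castella and M.-L. Hsieh, \emph{Heegner cycles and $p$-adic $L$-functions}, Math. Ann. 370 (2018).

\bibitem[ChH]{ChH} M. Chida and M.-L. Hsieh, \emph{On the anticyclotomic Iwasawa main conjecture for modular forms}, Compos. Math. 151 (2015).

\bibitem[DKSS]{DKSS} Z. Dvir, S. Kopparty, S. Saraf and M. Sudan, \emph{Extensions to the method of multiplicities, with applications to Kakeya sets and mergers}, SIAM J. Comput. 42 (2013).

\bibitem[EV]{EV} H. Esnault and E. Viehweg, \emph{Sur une minoration du degr\'e d'hypersurfaces s'annulant en certains points}, Math. Ann. 263 (1983).

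\bibitem[GR1]{GR1} \'E. Gaudron and G. R\'emond, \emph{Th\'eor\`eme des p\'eriodes et degr\'es minimaux d'isog\'enies}, Comment. Math. Helv. 89 (2014).

\bibitem[GR2]{GR2} \'E. Gaudron and G. R\'emond, \emph{Nombre de petits points sur une vari\'et\'e ab\'elienne}, J. Inst. Math. Jussieu (2025).

\bibitem[Gr]{Gr} B. Gross, \emph{Kolyvagin's work on modular elliptic curves}, in $L$-functions and arithmetic, Cambridge Univ. Press, 1991.

\bibitem[GKZ]{GKZ} B. Gross, W. Kohnen and D. Zagier, \emph{Heegner points and derivatives of $L$-series II}, Math. Ann. 278 (1987).

\bibitem[GZ]{GZ} B. Gross and D. Zagier, \emph{Heegner points and derivatives of $L$-series}, Invent. Math. 84 (1986).

\bibitem[HB]{HB} D. R. Heath-Brown, \emph{The density of rational points on curves and surfaces}, Ann. of Math. 155 (2002).

\bibitem[Ho]{Ho} B. Howard, \emph{Variation of Heegner points in Hida families}, Invent. Math. 167 (2007).

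\bibitem[IK]{IK} H. Iwaniec and E. Kowalski, \emph{Analytic number theory}, Amer. Math. Soc., 2004.

\bibitem[ILS]{ILS} H. Iwaniec, W. Luo and P. Sarnak, \emph{Low lying zeros of families of $L$-functions}, Publ. Math. IH\'ES 91 (2000).

\bibitem[JLZ]{JLZ} D. Jetchev, D. Loeffler and S. L. Zerbes, \emph{Heegner points in Coleman families}, Proc. London Math. Soc. 122 (2021).

\bibitem[Ko]{Ko} V. A. Kolyvagin, \emph{Euler systems}, The Grothendieck Festschrift II, Birkh\"auser, 1990.

\bibitem[KMV]{KMV} E. Kowalski, P. Michel and J. VanderKam, \emph{Non-vanishing of high derivatives of automorphic $L$-functions at the center of the critical strip}, J. Reine Angew. Math. 526 (2000).

\bibitem[Lau]{Lau} M. Laurent, \emph{Sur quelques r\'esultats r\'ecents de transcendance}, Ast\'erisque 198--200 (1991).

\bibitem[Laz]{Laz} R. Lazarsfeld, \emph{Positivity in algebraic geometry II}, Springer, 2004.

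\bibitem[LPV]{LPV} M. Longo, M. R. Pati and S. Vigni, \emph{Kolyvagin's conjecture for modular forms}, arXiv:2412.02303.

\bibitem[Mas]{Mas} D. Masser, \emph{Small values of heights on families of abelian varieties}, Lecture Notes in Math. 1290, Springer, 1987.

\bibitem[Maz]{Maz} B. Mazur, \emph{Modular curves and the Eisenstein ideal}, Publ. Math. IH\'ES 47 (1977).

\bibitem[Ne1]{Ne1} J. Nekov\'a\v r, \emph{Kolyvagin's method for Chow groups of Kuga--Sato varieties}, Invent. Math. 107 (1992).

\bibitem[Ne2]{Ne2} J. Nekov\'a\v r, \emph{On the $p$-adic height of Heegner cycles}, Math. Ann. 302 (1995).

\bibitem[NN]{NN} J. Nekov\'a\v r and W. Nizio\l, \emph{Syntomic cohomology and $p$-adic regulators for varieties over $p$-adic fields}, Algebra Number Theory 10 (2016).

\bibitem[Ph]{Ph} P. Philippon, \emph{Lemmes de z\'eros dans les groupes alg\'ebriques commutatifs}, Bull. Soc. Math. France 114 (1986).

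\bibitem[RS]{RS} O. Regev and N. Stephens-Davidowitz, \emph{A reverse Minkowski theorem}, Ann. of Math. 199 (2024).

\bibitem[Ri1]{Ri1} K. Ribet, \emph{Endomorphisms of semi-stable abelian varieties over number fields}, Ann. of Math. 101 (1975).

\bibitem[Ri2]{Ri2} K. Ribet, \emph{On modular representations of $\Gal(\bar\QQ/\QQ)$ arising from modular forms}, Invent. Math. 100 (1990).

\bibitem[Sa]{Sa} T. Saito, \emph{Modular forms and $p$-adic Hodge theory}, Invent. Math. 129 (1997).

\bibitem[Sc]{Sc} A. J. Scholl, \emph{Motives for modular forms}, Invent. Math. 100 (1990).

\bibitem[Se]{Se} J.-P. Serre, \emph{D\'ependance d'exponentielles $p$-adiques}, S\'eminaire Delange--Pisot--Poitou 7 (1965--66).

\bibitem[Ul]{Ul} E. Ullmo, \emph{Hauteur de Faltings de quotients de $J_0(N)$, discriminants d'alg\`ebres de Hecke et congruences entre formes modulaires}, Amer. J. Math. 122 (2000).

\bibitem[Vi]{Vi} S. Vigni, \emph{Analytic rank one propagation in Hida families}, arXiv:2608.13145.

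\bibitem[Wa]{Wa} H. Wang, \emph{Indivisibility of Heegner cycles over Shimura curves and Selmer groups}, arXiv:2006.11640.

\bibitem[Zh]{Zh} S.-W. Zhang, \emph{Heights of Heegner cycles and derivatives of $L$-series}, Invent. Math. 130 (1997).

\end{thebibliography}

\end{document}
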